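\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{setup}[thm]{Setup}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hyp}{\mathbb{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sv}[1]{\|#1\|}
\newcommand{\isv}[1]{\|#1\|_{\Z}}
\newcommand{\ifsv}[1]{\boldsymbol{|}#1\boldsymbol{|}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\mass}{mass}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Isom}{Isom}

\title[Optimal parameter spaces and stable complexity]
{Optimal parameter spaces and stable complexity\\ of hyperbolic $3$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

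\begin{document}

\begin{abstract}
We determine all parameter spaces that realise the simplicial volume of a closed hyperbolic $3$-manifold: they are the ones that weakly contain the action on the space of tessellations of~$\Hyp^3$ by regular ideal tetrahedra. The proof produces geodesic triangulations. It follows that the stable number of tetrahedra of every closed aspherical $3$-manifold equals its simplicial volume, which answers a question of Francaviglia, Frigerio, and Martelli. On the other hand, Bernoulli shifts and certain Farber chains are not optimal. In particular, the fixed price problem for integral foliated simplicial volume has a negative answer.
\end{abstract}

\maketitle

\section{Introduction}

The simplicial volume~$\sv M$ of an oriented closed connected manifold~$M$ has several integral approximations from above. Every probability measure preserving action of~$\pi_1(M)$ on a space~$X$ gives a parametrised simplicial volume~$\ifsv M^X$, and the infimum of these numbers is the integral foliated simplicial volume~$\ifsv M$. Counting the simplices of integral cycles in finite coverings gives the stable integral simplicial volume~$\isv M^\infty$. Counting the simplices of triangulations instead gives the stable $\Delta$-complexity~$\sigma_\infty(M)$ of Milnor and Thurston~\cite{MT}.

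For closed hyperbolic $3$-manifolds, L\"oh and Pagliantini~\cite[Theorem~1.1]{LP} proved that
\[ \ifsv M = \sv M = \frac{\vol(M)}{v_3}, \]
where $v_3$ is the volume of the regular ideal tetrahedron. Frigerio, L\"oh, Pagliantini, and Sauer~\cite[Theorem~1.7]{FLPS} showed that the profinite completion realises this value, so that $\isv M^\infty=\sv M$. Fauser, L\"oh, Moraschini, and Quintanilha~\cite{FLMQ} extended this to all closed aspherical $3$-manifolds. These results leave two problems open. Which parameter spaces are optimal? Can the efficient cycles be replaced by triangulations? We solve both.

Let $Y$ be the space of all tessellations of~$\Hyp^3$ by regular ideal tetrahedra. It is a homogeneous space of~$G:=\Isom^+(\Hyp^3)$ and carries an invariant probability measure.

\begin{thm}[optimal parameter spaces]\label{thm:main}
Let $M=\Gamma\backslash\Hyp^3$ be an oriented closed connected hyperbolic $3$-manifold and let $X$ be a standard $\Gamma$-space. Then
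\[ \ifsv M^X=\sv M \quad\Longleftrightarrow\quad \text{$X$ weakly contains~$Y$}. \]
In particular, $\ifsv M^Y=\sv M$.
\end{thm}

The implication from right to left is proved by constructing triangulations. The construction also works in the presence of cusps:

\begin{thm}[efficient geodesic triangulations]\label{thm:tri}
Let $M$ be an oriented connected complete hyperbolic $3$-manifold of finite volume and let $\eps>0$. Then some finite covering~$W$ of~$M$ has a geodesic triangulation with at most
\[ (1+\eps)\cdot\frac{\vol(W)}{v_3} \]
tetrahedra. If $M$ is closed, the triangulation is simplicial. Otherwise, it has an ideal vertex at each cusp, in addition to its finite vertices.
\end{thm}

\begin{cor}[stable complexity of $3$-manifolds]\label{cor:complexity}
Every oriented closed connected aspherical $3$-manifold~$M$ satisfies
\[ \sigma_\infty(M)=\sv M. \]
For the stable Matveev complexity, $c_\infty(M)=\sv M$ holds for all oriented closed connected $3$-manifolds.
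\end{cor}

Francaviglia, Frigerio, and Martelli~\cite{FFM} asked whether this equality holds in the hyperbolic case. They proved it when all hyperbolic JSJ pieces are commensurable with the figure-eight knot complement, and they found closed hyperbolic manifolds for which $\sigma_\infty(M)/\sv M$ is arbitrarily close to~$1$. To our knowledge, $\sigma_\infty$ was not known for any closed hyperbolic $3$-manifold. In dimensions at least~$4$, the equality fails for all closed hyperbolic manifolds~\cite{FFM}.

The implication from left to right in Theorem~\ref{thm:main} turns dynamical obstructions into strict lower bounds. We write $\sigma$ for the minimal number of tetrahedra in a triangulation.

\begin{thm}[failure of fixed price]\label{thm:price}
Let $M$ be an oriented closed connected hyperbolic $3$-manifold with fundamental group~$\Gamma$.
\begin{enumerate}
\item Every non-trivial Bernoulli shift~$X$ of~$\Gamma$ satisfies $\ifsv M^X>\sv M$.
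\item There is a Farber chain~$(\Gamma_n)_n$ in~$\Gamma$ whose coverings~$M_n$ satisfy
\[ \lim_{n\to\infty}\frac{\isv{M_n}}{[\Gamma:\Gamma_n]}>\sv M
\quad\text{and}\quad
\lim_{n\to\infty}\frac{\sigma(M_n)}{[\Gamma:\Gamma_n]}>\sv M. \]
\end{enumerate}
\end{thm}

The first part answers the question on Bernoulli shifts of L\"oh and Pagliantini~\cite[Question~4.21]{LP}. It also settles the fixed price problem for manifolds~\cite[Question~1.13]{FLPS}\cite[Question~1.5]{LS}, which asks whether all essentially free parameter spaces give the same value. Along a chain that is cofinal among the finite index subgroups, both limits in the second part equal~$\sv M$. Hence, these limits depend on the Farber chain.

The proofs build on the following earlier ideas. Passing to finite coverings by weak containment is the method of~\cite{FLPS}. The efficient triangulations are obtained by applying the convex hull construction of Epstein and Penner~\cite{EP} to a net placed deep inside the horoballs of an approximate tessellation. The converse direction of Theorem~\ref{thm:main} is an integral counterpart of Jungreis' analysis of efficient real cycles~\cite{Jungreis} (see also~\cite{FGM}). The obstruction for Bernoulli shifts is Bowen's entropy for free groups~\cite{Bowen}. Bowen, Michelen, and Perkins~\cite[Section~6]{BMP} use a closely related entropy obstruction to show that lattice actions are not weak Poisson factors. For chains, we combine entropy with a separation argument in the spirit of Gamarnik and Sudan~\cite{GS}.

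The subgroups in Theorem~\ref{thm:price} come from random coverings of a fibre surface, and our method does not make them normal:

\begin{question}
Can the chain in Theorem~\ref{thm:price} be chosen to consist of normal subgroups?
\end{question}

\subsection*{Organisation of this article}
Section~\ref{sec:prelim} collects the definitions and basic facts. The triangulations are constructed in Section~\ref{sec:del}. In Section~\ref{sec:converse}, we recover tessellations from efficient cycles. Theorem~\ref{thm:main}, Theorem~\ref{thm:tri}, and Corollary~\ref{cor:complexity} are deduced in Section~\ref{sec:proofs}. Section~\ref{sec:price} contains the proof of Theorem~\ref{thm:price}.

\section{Parameter spaces and regular tessellations}\label{sec:prelim}

Throughout, $M=\Gamma\backslash\Hyp^3$ is an oriented hyperbolic manifold of finite volume. Simplicial volumes of~$M$ are considered only when $M$ is closed; then $\sv M=\vol(M)/v_3$ by the theorem of Gromov and Thurston~\cite{Gromov}.

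\subsection{Simplicial volumes and complexities}

A \emph{standard $\Gamma$-space} is a standard Borel probability space~$(X,\mu)$ with a measure preserving $\Gamma$-action. An \emph{$X$-parametrised fundamental cycle} is a cycle
\[ c=\sum_{j=1}^k f_j\otimes\sigma_j\in L^\infty(X,\Z)\otimes_{\Z\Gamma}C_3(\Hyp^3,\Z) \]
that is homologous to an integral fundamental cycle~$c_\Z$ of~$M$. If the $\sigma_j$ lie in different $\Gamma$-orbits, its norm is $\sum_j\int_X|f_j|\,d\mu$. The infimum of these norms is~$\ifsv M^X$, and $\ifsv M^X\geq\sv M$~\cite[Proposition~4.6]{LP}.

For $x\in X$, we set
\[ c_x:=\sum_{\gamma\in\Gamma}\sum_{j=1}^k f_j(\gamma^{-1}x)\cdot\gamma\sigma_j. \]
If $c$ is a parametrised fundamental cycle, then almost every~$c_x$ is a locally finite fundamental cycle of~$\Hyp^3$~\cite[Lemma~2.5]{FLPS}. The converse also holds. Indeed, if almost every~$c_x$ is a cycle, then so is~$c$. By Poincar\'e duality, $c$ is then homologous to~$f\cdot c_\Z$ for an invariant function~$f$, and $c_x$ represents $f(x)$ times the fundamental class.

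We write $\isv M$ for the minimal norm of an integral fundamental cycle. In the definition of~$\sigma(M)$, a triangulation is any glueing of tetrahedra along their facets. The Matveev complexity~$c(N)$ of a compact $3$-manifold~$N$ is the minimal number of vertices of a simple spine, where the complement of a spine consists of a collar of~$\partial N$ and open balls. The stable versions $\isv{\,\cdot\,}^\infty$, $\sigma_\infty$, $c_\infty$ are obtained by dividing by the degree and taking the infimum over all finite coverings.

A \emph{chain} is a descending sequence~$(\Gamma_n)_n$ of finite index subgroups, and its \emph{coset tree} is the standard $\Gamma$-space~$\varprojlim\Gamma/\Gamma_n$. The chain is \emph{Farber} if, for each $\gamma\neq1$, the proportion of fixed points of~$\gamma$ in~$\Gamma/\Gamma_n$ tends to~$0$.

\subsection{Equivariant families}

We fix a Dirichlet domain~$D$ for~$\Gamma$ and remove part of its boundary so that its translates partition~$\Hyp^3$. A \emph{family over~$X$} is a measurable assignment $x\mapsto\mathcal C_x$ with $\mathcal C_{\gamma x}=\gamma\mathcal C_x$. If the $\mathcal C_x$ are subsets of~$\Hyp^3$, we set $\mass(\mathcal C):=\int_X\vol(\mathcal C_x\cap D)\,d\mu$. If they are countable collections of objects, such as points or tetrahedra, we mark each object equivariantly with a point of~$\Hyp^3$. Then $\mass(\mathcal C)$ denotes the expected number of objects marked in~$D$. For $X=\Gamma/\Gamma'$, this is the number of objects in~$\Gamma'\backslash\Hyp^3$ divided by~$[\Gamma:\Gamma']$.

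If each object~$P$ is equivariantly assigned a Borel set~$A(P)\subset\Hyp^3$, then summing over the translates of~$D$ and using the invariance of~$\mu$ gives
\begin{equation}\label{eq:mtp}
\int_X\sum_{P\in\mathcal C_x}\vol\bigl(A(P)\cap D\bigr)\,d\mu
=\int_X\ \sum_{P\in\mathcal C_x\text{ marked in }D}\vol A(P)\,d\mu.
\end{equation}
In the same way, the mass does not depend on the marking, and an equivariant map $\mathcal C\to\mathcal C'$ that is at most $k$-to-one yields $\mass(\mathcal C)\leq k\cdot\mass(\mathcal C')$.

\subsection{The space of regular ideal tessellations}

Let $\mathcal O$ be the ring of Eisenstein integers. The regular ideal tetrahedron with vertices $\infty,0,1,e^{\pi i/3}$ generates by reflections a tessellation~$T_0$. Its stabiliser in~$G$ is the non-uniform lattice $\Theta=\mathrm{PGL}_2(\mathcal O)$, which acts transitively on the vertices. Thus $Y=G/\Theta$.

We write $m$ for the invariant probability measure on~$Y$, and $d$ for the metric induced by a right-invariant Riemannian metric on~$G$. Each element of~$G$ acts on~$Y$ by a bi-Lipschitz map. The $\Gamma$-action on~$Y$ is essentially free, and by Moore's theorem every infinite subgroup of~$\Gamma$ acts ergodically.

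The vertices of~$T_0$ are the points $v=a/c$ with $a,c\in\mathcal O$ coprime. In upper half-space coordinates~$(z,y)$, the functions
\[ b_{a/c}(z,y):=\log\frac{|cz-a|^2+|c|^2y^2}{y} \]
form a $\Theta$-equivariant system of Busemann functions. The horoballs $\{b_v<0\}$ are disjoint, and so $b_v+b_{v'}\geq0$ for $v\neq v'$. Translating by~$G$, we obtain such functions for the vertices of every $T\in Y$. We set
\[ h_T:=\min\{b_v\mid v\text{ is a vertex of }T\}. \]
This function is $1$-Lipschitz, and $h_T(p)$ is continuous in~$(T,p)$. Computing the volume of a cusp shows that, for all $p\in\Hyp^3$ and $t\geq0$,
\begin{equation}\label{eq:cusp}
m\bigl(\{T\mid h_T(p)\leq-t\}\bigr)=\mathrm{const}\cdot e^{-2t}.
\end{equation}

\begin{lem}[nearest horoballs]\label{lem:ford}
There is a $\kappa>0$ such that the following hold for all $T\in Y$ and $p\in\Hyp^3$.
\begin{enumerate}
\item We have $h_T(p)\leq1/4$.
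\item The number of vertices~$v$ with $b_v(p)\leq h_T(p)+3$ is universally bounded.
\item Any four distinct vertices~$v$ with $b_v(p)\leq h_T(p)+\kappa$ span a tetrahedron of~$T$.
\end{enumerate}
\end{lem}

\begin{proof}
We may assume that $T=T_0$ and that the minimum at $p=(z,y)$ is attained by~$\infty$. Then $|z-a|^2+y^2\geq1$ for all $a\in\mathcal O$. Some $a$ satisfies $|z-a|^2\leq1/3$, so $y^2\geq2/3$. This gives~(1). It also shows that no vertex~$a/c$ with $|c|^2\geq3$ attains the minimum. Hence, all other minimising vertices are points of~$\mathcal O$ nearest to~$z$, and so all minimising vertices belong to one tetrahedron.

If two distinct vertices satisfy the inequality in~(2), then $h_T(p)\geq-3/2$. This region is compact modulo~$\Theta$, and on a compact set only finitely many of the~$b_v$ take values below~$4$. This proves~(2), and (3) follows from the previous paragraph by compactness.
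\end{proof}

\subsection{Weak containment}

A standard $\Gamma$-space~$(X,\mu)$ \emph{weakly contains}~$Y$ if the following holds: for all Borel sets $A_1,\dots,A_k\subset Y$, all finite $E\subset\Gamma$, and all $\eps>0$, there are Borel sets $B_1,\dots,B_k\subset X$ with
\[ |m(\gamma A_i\cap A_j)-\mu(\gamma B_i\cap B_j)|<\eps \]
for all $i,j$ and all $\gamma\in E$. We use a reformulation in terms of maps.

\begin{defi}[modelling]
A sequence~$(X_n,\mu_n)_n$ of standard $\Gamma$-spaces \emph{models}~$Y$ if there are measurable maps $\tau_n\colon X_n\to Y$ such that $(\tau_n)_*\mu_n\to m$ weakly and, for all $\gamma\in\Gamma$,
\[ d\bigl(\tau_n(\gamma x),\gamma\tau_n(x)\bigr)\longrightarrow0\quad\text{in measure}. \]
\end{defi}

\begin{lem}[weak containment via maps]\label{lem:wc}
A standard $\Gamma$-space~$X$ weakly contains~$Y$ if and only if the constant sequence~$X$ models~$Y$. In this case, $X$ is essentially free. If $X$ is the coset tree of a chain~$(\Gamma_n)_n$, these conditions hold if and only if $(\Gamma/\Gamma_n)_n$ models~$Y$.
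\end{lem}

\begin{proof}
The conditions on~$\tau_n$ say that the law of $(\tau_n(x),\tau_n(\gamma x))$ converges to the law of~$(T,\gamma T)$, where $T$ has law~$m$. Given such maps, we approximate the~$A_j$ by sets with null boundary and take preimages. This proves weak containment. Moreover, the limit law gives measure~$0$ to the diagonal if $\gamma\neq1$, so the fixed set of~$\gamma$ in~$X$ is null.

Conversely, take a finite partition of~$Y$ whose members have small diameter, except for one of small measure. Weak containment, with $1\in E$, provides corresponding subsets of~$X$, which form a partition after a small modification. We map each of them to a point of the corresponding member. Taking finer partitions, larger~$E$, and smaller~$\eps$ gives the maps~$\tau_n$.

Finally, a measurable map on a coset tree is a limit in measure of maps that factor through the sets~$\Gamma/\Gamma_n$.
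\end{proof}

The following result rests on work of Kechris~\cite{Kechris} and of Bowen and Tucker-Drob~\cite{BT}, together with the virtual fibring theorems of Agol~\cite{Agol} and Wise.

\begin{thm}[{\cite[Section~3]{FLPS}\cite[Section~5]{FLMQ}}]\label{thm:emd}
The profinite completion of~$\Gamma$ weakly contains every ergodic standard $\Gamma$-space.
\end{thm}

\section{Efficient Delaunay triangulations}\label{sec:del}

In this section, we turn approximate tessellations into exact triangulations. Here $M$ may have cusps. We fix $\eta:=\min(\kappa/5,1/20)$ and call a set \emph{$\eta$-separated} if its points have mutual distances greater than~$\eta$.

\subsection{Delaunay triangulations}

We use the hyperboloid model, with the bilinear form normalised by $(p,q)=\cosh d(p,q)$ for $p,q\in\Hyp^3$.

\begin{setup}\label{set:del}
Let $R>0$. Let $\mathcal B$ be a $\Gamma$-invariant system of open horoballs, one at each parabolic fixed point, at mutual distances greater than~$2R+2$. Let $K$ be the complement of their union; it is compact modulo~$\Gamma$. We write $B=\{p\mid(p,w_B)<1\}$ for $B\in\mathcal B$, where $w_B$ is a light-like vector. Let $S\subset K$ be an $\eta$-separated set such that every point of~$K$ is within distance~$R$ of~$S$.

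The \emph{sites} are the points of~$S$ and the vectors~$w_B$, the latter being viewed as ideal points. A site is \emph{nearest} to $q\in\Hyp^3$ if it minimises~$(q,\,\cdot\,)$ among all sites.
\end{setup}

\begin{lem}[Delaunay decomposition]\label{lem:del}
In this situation, $\Hyp^3$ has a canonical locally finite face-to-face decomposition into convex polyhedra with the following property. Each polyhedron has a \emph{centre}~$q\in K$ and is the convex hull of the sites nearest to~$q$. Its finite vertices are within distance~$R$ of~$q$. It has at most one ideal vertex, whose horoball is within distance~$R$ of~$q$.
\end{lem}

\begin{proof}
Consider the convex set
\[ \Pi:=\{u\in\R^4\mid(u,s)\geq1\text{ for all sites }s\}. \]
Since $S$ accumulates at all points of~$\partial\Hyp^3$, the set~$\Pi$ lies in the closed future cone. It contains no light-like vector~$u$. Indeed, such a~$u$ is not proportional to any~$w_B$. So a ray towards~$u$ meets~$K$ at arbitrarily large times, and hence $\inf_{s\in S}(u,s)=0$.

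On a compact subset of the open cone, only finitely many of the constraints can be active. Thus $\Pi$ is locally polyhedral. For each $p\in\Hyp^3$, the function~$(p,\,\cdot\,)$ is proper on~$\Pi$, locally uniformly in~$p$, and so it attains its minimum at a vertex. Therefore, the normal cones at the vertices of~$\Pi$ cut out a locally finite face-to-face decomposition of~$\Hyp^3$. The normal cone at a vertex~$u$ is spanned by the active constraints, that is, by the sites nearest to $q:=u/\sqrt{(u,u)}$.

For a point of~$B\in\mathcal B$, the only nearest site is~$w_B$. Hence $q\in K$, and the nearest sites~$s$ satisfy $(q,s)\leq\cosh R$. This gives the distance bounds.
\end{proof}

Suppose that the points of~$S$ are labelled by integers, with distinct labels on distinct points at distance at most~$2R$. Putting the ideal vertex last, we obtain compatible total orders on the vertices of the polyhedra. We triangulate each face, by induction on the dimension, by coning from its first vertex. The result is the \emph{Delaunay triangulation} of the labelled set~$S$. It is an ordered geodesic triangulation without new vertices. Each tetrahedron inherits the centre of its polyhedron.

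\subsection{The local model}

Next, we consider sets~$S$ that locally look like a net in the union of horoballs $\{h_T\leq-t\}$. The distance from a point~$q$ to this union is $\max(0,h_T(q)+t)$.

\begin{lem}[local model]\label{lem:local}
There is a universal constant~$C$ such that the following holds for every $\eps>0$ and all sufficiently large~$t$. Let $T\in Y$, let $q\in\Hyp^3$, and let $S$ be an $\eta$-separated set with
\begin{itemize}
\item[(a)] $h_T(s)\leq-t+\eta$ for all $s\in S\cap B(q,t+3)$,
\item[(b)] $d(q,S)\leq\max(0,h_T(q)+t)+4\eta$.
\end{itemize}
Then:
\begin{enumerate}
\item At most $C$ points of~$S$ are within distance $d(q,S)+2$ of~$q$.
\item If four points of~$S$ at distance~$d(q,S)$ from~$q$ have mutual distances greater than~$C$, they span a tetrahedron of volume at least~$v_3-\eps$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $r:=h_T(q)+t$. If $r\leq0$, then $d(q,S)\leq4\eta$; so (1) is a packing bound and (2) is vacuous. Let $r>0$, and let $s\in S$ satisfy $d(q,s)\leq d(q,S)+2$. As $r\leq t+1/4$, condition~(a) provides a vertex~$v$ of~$T$ with $b_v(s)\leq-t+\eta$. By~(b),
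\begin{equation}\label{eq:near}
b_v(q)\leq b_v(s)+d(q,s)\leq h_T(q)+5\eta+\bigl(d(q,s)-d(q,S)\bigr).
\end{equation}
By Lemma~\ref{lem:ford}(2), only boundedly many vertices~$v$ arise in this way.

Let $q_v$ be the point at distance~$r$ from~$q$ on the ray towards~$v$. We claim that $d(s,q_v)\leq C_0$ for a universal constant~$C_0$. Choose upper half-space coordinates with $v=\infty$, $q_v=(0,1)$, $q=(0,e^{-r})$, and write $s=(z,y)$. From $b_v(q)-b_v(s)\geq r-\eta$ we obtain $y\geq e^{-\eta}$. Moreover,
\[ \frac{|z|^2+y^2+e^{-2r}}{2ye^{-r}}=\cosh d(q,s)\leq e^{r+3}, \]
so $|z|^2+y^2\leq2e^3y$. These two inequalities confine~$s$ to a fixed compact set, which proves the claim. Now (1) follows by packing.

For~(2), we take $C\geq2C_0$. The four points then belong to four distinct vertices~$v$. By~\eqref{eq:near} and Lemma~\ref{lem:ford}(3), these span a tetrahedron of~$T$, which we move to a standard position. All four vertices satisfy $b_v(q)\leq1/2$. So $q$ lies in a fixed compact set, and $r\geq t-1/2$. As $t\to\infty$, the four points therefore converge uniformly to the vertices of the standard regular ideal tetrahedron. The claim follows because volume is continuous at non-degenerate, possibly ideal, tetrahedra.
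\end{proof}

\subsection{Counting tetrahedra}

\begin{prop}[from tessellations to triangulations]\label{prop:upper}
Let $(X_n,\mu_n)_n$ model~$Y$, and suppose that every $\gamma\neq1$ acts without fixed points on~$X_n$ for all large~$n$. Let $\eps'>0$. Then there are $R$ and $\mathcal B$ as in Setup~\ref{set:del}, and a $\Gamma$-invariant set $V\subset K$ with finitely many orbits, with the following property. For all large~$n$, there is a family~$\mathcal D$ over~$X_n$ of Delaunay triangulations of labelled sets $S_x\subset V$ as in Setup~\ref{set:del}, whose tetrahedra have mass at most $\vol(M)/v_3+\eps'$.
\end{prop}

\begin{proof}
We fix $\eps\in(0,v_3)$, then a large~$t$ as in Lemma~\ref{lem:local}, and then $\delta>0$. Let $R:=t+1$ and $\rho:=3t+10$. We choose~$\mathcal B$ so deep in the cusps that the $\rho$-neighbourhood of its image in~$M$ has volume at most~$\delta$. We choose~$V$ so that every point of~$K$ is within distance~$\eta$ of~$V$. Constants denoted by~$C_i$ are universal, and those denoted by~$L_i(t)$ depend only on~$t$.

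\emph{Step 1: Good points.}
Let $\tau_n$ be the modelling maps. For $x\in X_n$ and $p\in\gamma D$, we set
\[ T(x,p):=\gamma\tau_n(\gamma^{-1}x)\qquad\text{and}\qquad g_x(p):=h_{T(x,p)}(p). \]
Both are equivariant. A point~$p$ is \emph{good} for~$x$ if $B(p,\rho)\subset K$ and $|g_x-h_{T(x,p)}|\leq\eta$ on~$B(p,\rho)$. Let $Z_x$ be the set of points that are not good.

The $\rho$-neighbourhood of $D\cap K$ is bounded and meets only finitely many translates~$\gamma D$. For each of these, $\gamma\tau_n(\gamma^{-1}x)$ and $\tau_n(x)$ become close in measure, and their laws are tight. Since $h$ is continuous, we obtain
\begin{equation}\label{eq:bad}
\limsup_{n\to\infty}\mass(Z)\leq\delta.
\end{equation}
Furthermore, \eqref{eq:cusp}, weak convergence of the laws, and Fatou's lemma give
\begin{equation}\label{eq:deep}
\limsup_{n\to\infty}\mass\{g\leq1-t\}\leq C_1e^{-2t}\vol(M).
\end{equation}

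\emph{Step 2: The vertices.}
Join $(x,v)$ and $(x,v')$ in $X_n\times V$ if $0<d(v,v')\leq2R$. On the quotient by~$\Gamma$, this defines a Borel graph of bounded degree. A loop can only come from a fixed point of one of finitely many non-trivial elements of~$\Gamma$. So for large~$n$ there are no loops, and the graph has a Borel colouring with finitely many colours~\cite[Proposition~4.6]{KST}. We use the colours as labels.

Going through the colours in order, we greedily select a maximal $\eta$-separated subset
\[ S'_x\subset\{v\in V\mid g_x(v)\leq-t\}. \]
Going through them again, we add each point of~$V$ whose distance from all points selected so far exceeds~$t+1/2$. The resulting set~$S_x$ is as in Setup~\ref{set:del}, and it depends measurably and equivariantly on~$x$. Let $\mathcal D_x$ be its Delaunay triangulation.

Let $p$ be good, let $T:=T(x,p)$, and let $q\in B(p,2t+8)$. Take a point of $\{h_T\leq-t\}$ closest to~$q$ and move it by~$2\eta$ deeper into its horoball. Within distance~$\eta$ of the new point, there is a $v\in V$. It lies in~$B(p,\rho)$ and satisfies $h_T(v)\leq-t-\eta$, whence $g_x(v)\leq-t$. By maximality of~$S'_x$, we conclude that
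\[ d(q,S'_x)\leq\max(0,h_T(q)+t)+4\eta<t+1/2. \]
In particular, $S_x$ and $S'_x$ agree in~$B(p,2t+8)$, and all their points in this ball satisfy $h_T\leq-t+\eta$. Hence, Lemma~\ref{lem:local} applies to $T$ and~$S_x$ at every $q\in B(p,1)$. No ideal site is nearest to such a point~$q$.

\emph{Step 3: The count.}
The tetrahedra of~$\mathcal D_x$ have disjoint interiors. By~\eqref{eq:mtp}, those of volume at least $v_3-\eps$ have mass at most $\vol(M)/(v_3-\eps)$. Let $\mathcal E_x$ be the collection of the remaining ones, and let $e_x(p)$ be the number of members of~$\mathcal E_x$ with centre in~$B(p,1)$. Lemma~\ref{lem:del} and packing show that $e_x(p)\leq L_1(t)$ for all~$p$.

Now let $p$ be good. The vertices of a tetrahedron with centre in~$B(p,1)$ are within distance $d(p,S_x)+2$ of~$p$. So $e_x(p)\leq C^4$, by Lemma~\ref{lem:local}(1). If $e_x(p)>0$, then Lemma~\ref{lem:local}(2) provides distinct points $s,s'\in S'_x$ with $d(s,s')\leq C$ such that $p$ lies in the $1$-neighbourhood of
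\[ \{q\in\Hyp^3\mid d(q,s)=d(q,s')\leq R\}. \]
This set is a disc of radius at most~$R$ in a hyperbolic \emph{plane}. Its $1$-neighbourhood therefore has volume at most~$C_2e^t$. For each~$s$, there are only boundedly many choices for~$s'$. Integrating~$e_x$ over $X_n\times D$ and applying~\eqref{eq:mtp} to both sides, we obtain
\[ \mass(\mathcal E)\leq L_2(t)\cdot\mass(Z)+C_3e^t\cdot\mass(S'). \]
The balls of radius~$\eta/2$ around the points of~$S'_x$ are disjoint, and every good point in such a ball satisfies $g_x\leq1-t$. Thus
\[ \mass(S')\leq C_4\cdot\bigl(\mass(Z)+\mass\{g\leq1-t\}\bigr). \]
Together with \eqref{eq:bad} and~\eqref{eq:deep}, this yields
\[ \limsup_{n\to\infty}\mass(\mathcal D)\leq\frac{\vol(M)}{v_3-\eps}+C_5e^{-t}\vol(M)+L_3(t)\cdot\delta. \]
Choosing $\eps$, $t$, and $\delta$ in this order makes the right hand side smaller than $\vol(M)/v_3+\eps'$.
\end{proof}

\section{From efficient cycles to tessellations}\label{sec:converse}

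In this section, $M$ is closed. The following notion lets us treat cycles and triangulations simultaneously.

\begin{defi}[geodesic cycle]
A \emph{geodesic cycle over~$X$} is a family~$\mathcal C$ of collections of oriented, possibly degenerate, geodesic tetrahedra, called \emph{pieces}, together with an equivariant measurable pairing of their facets, such that:
\begin{itemize}
\item the pieces come from finitely many $\Gamma$-orbits and occur with bounded multiplicities;
\item paired facets coincide and have opposite induced orientations;
\item almost every point of~$\Hyp^3$ is covered with algebraic multiplicity~$1$.
\end{itemize}
\end{defi}

Let $c$ be an $X$-parametrised fundamental cycle. After straightening, we write each~$c_x$ as a sum of simplices with coefficients~$\pm1$ and pair off the facets that cancel in~$\partial c_x$. The pairing can be chosen equivariantly and measurably, because $\Gamma$ acts freely on singular triangles and there are only finitely many local configurations. This gives a geodesic cycle whose mass is at most the norm of~$c$. Similarly, straightening and lifting an integral fundamental cycle or a triangulation of $\Gamma'\backslash\Hyp^3$ with $k$ tetrahedra gives a geodesic cycle over~$\Gamma/\Gamma'$ of mass at most~$k/[\Gamma:\Gamma']$.

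\begin{lem}[invariant measures]\label{lem:haar}
The only $\Gamma$-invariant Borel probability measure on~$Y$ is~$m$.
\end{lem}

\begin{proof}
An atom would have a finite orbit. A finite index subgroup of the uniform lattice~$\Gamma$ would then lie in a conjugate of the non-uniform lattice~$\Theta$, which is impossible. By Benoist and Quint~\cite[Th\'eor\`eme~1.1]{BQ}, a non-atomic probability measure on the quotient of a connected simple real Lie group by a lattice is the Haar measure if it is invariant under a finitely generated Zariski dense subgroup. This applies to~$\Gamma$ by the Borel density theorem.
\end{proof}

\begin{prop}[efficient cycles model~$Y$]\label{prop:lower}
For each~$n$, let $\mathcal C^n$ be a geodesic cycle over~$(X_n,\mu_n)$. If $\mass(\mathcal C^n)\to\sv M$, then $(X_n)_n$ models~$Y$.
\end{prop}

\begin{proof}
Choose positive numbers $\eps_n\to0$ with $\mass(\mathcal C^n)\leq\sv M+\eps_n^2$. A piece is \emph{big} if its signed volume is at least $v_3-\eps_n$, and \emph{small} otherwise. All signed volumes are at most~$v_3$. By~\eqref{eq:mtp}, the expected sum of the signed volumes of the pieces marked in~$D$ is $\vol(M)=v_3\sv M$. Hence, the small pieces have mass at most~$v_3\eps_n$.

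Let $O_x$ be the set of points covered by at least two big pieces. Almost every such point is also covered by a negatively oriented piece, which is small. Therefore,
\begin{equation}\label{eq:overlap}
\mass(O)\leq v_3^2\eps_n\longrightarrow0.
\end{equation}

\emph{Step 1: The tessellation of a big piece.}
Let $\Delta_0$ be a tetrahedron of~$T_0$, with centre~$o$. Tetrahedra whose volumes tend to~$v_3$ converge to~$\Delta_0$ up to isometry~\cite[Proposition~3.14]{FFM}. So we can equivariantly choose an element $g_P\in G$ for each big piece~$P$ such that $g_P^{-1}P\to\Delta_0$, uniformly as $n\to\infty$. We mark~$P$ at~$g_Po$ and set $T(P):=g_PT_0$.

Suppose that big pieces $P$ and~$P'$ are paired along a facet. Both $g_P^{-1}$ and $g_{P'}^{-1}$ take the vertices of this facet close to three distinct vertices of~$\Delta_0$. Hence, $g_P^{-1}g_{P'}$ stays in a compact subset of~$G$. The two pieces lie on opposite sides of the facet. So every limit of $g_P^{-1}P'$, and of $g_P^{-1}g_{P'}\Delta_0$, is the reflection of~$\Delta_0$ in the corresponding facet.

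The pairing defines a $4$-regular graph on the pieces. Call~$P$ \emph{$k$-deep} if all pieces within graph distance~$k$ of~$P$ are big. For fixed~$k$, iterating the previous paragraph gives the following, uniformly for all $k$-deep pieces~$P$ as $n\to\infty$:
\begin{itemize}
\item[(i)] after applying~$g_P^{-1}$, every tetrahedron of~$T_0$ within $k$ steps of~$\Delta_0$ is approximated by a piece within graph distance~$k$ of~$P$;
\item[(ii)] every piece~$P'$ within graph distance~$k$ of~$P$ satisfies $g_P^{-1}T(P')\to T_0$.
\end{itemize}
The pieces that are not $k$-deep have mass at most $5^kv_3\eps_n$.

\emph{Step 2: Nearby pieces have nearby tessellations.}
Fix $r>0$. We claim that
\begin{equation}\label{eq:agree}
\sup\bigl\{d(T(P),T(P'))\bigm|P,P'\in\mathcal C^n_x\text{ big, marked in }B(o,r)\bigr\}\longrightarrow0
\end{equation}
in measure. Choose~$k$ so that the tetrahedra of~$T_0$ within $k$ steps of~$\Delta_0$ cover $B(o,2r+1)$. With probability tending to~$1$, all big pieces marked in~$B(o,r)$ are $k$-deep. Let $P,P'$ be two of them. By~(i), the pieces within graph distance~$k$ of~$P$ cover $B(o,r+1)$ up to a set whose volume tends to~$0$.

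For large~$n$, the piece~$P'$ contains a ball of a universal radius $r_0<1$ around its marked point. If $P'$ is not within graph distance~$k$ of~$P$, then at least half of this ball lies in~$O_x$. By~\eqref{eq:overlap} and Markov's inequality, the probability that this happens for some pair tends to~$0$. In the remaining case, (ii) applies. This proves~\eqref{eq:agree}.

\emph{Step 3: Big pieces exist near~$o$.}
Let $E_{n,r}\subset X_n$ be the event that no big piece is marked in~$B(o,r+1)$. On this event, almost every point of~$B(o,1)$ lies in a small piece, or in a big piece at distance at least~$r$ from its marked point. The volume of $P\setminus B(g_Po,r)$ converges to the volume of $\Delta_0\setminus B(o,r)$, uniformly over the big pieces. As $B(o,1)$ meets only finitely many translates of~$D$, formula~\eqref{eq:mtp} gives
\[ \limsup_{n\to\infty}\mu_n(E_{n,r})\leq\mathrm{const}\cdot\vol\bigl(\Delta_0\setminus B(o,r)\bigr), \]
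with a constant depending only on $M$ and~$D$. The right hand side tends to~$0$ as $r\to\infty$.

\emph{Step 4: The maps.}
Let $\tau_n(x):=T(P)$, where $P$ is a measurably chosen big piece of~$\mathcal C^n_x$ whose marked point is closest to~$o$. If there is no big piece, let $\tau_n(x):=T_0$. By Step~3, the laws of the~$\tau_n$ are tight. For $\gamma\in\Gamma$, we have $\gamma^{-1}\tau_n(\gamma x)=T(P')$ for a big piece of~$\mathcal C^n_x$ marked closest to~$\gamma^{-1}o$, whenever big pieces exist. Steps 2 and~3 show that $d(\tau_n(\gamma x),\gamma\tau_n(x))\to0$ in measure. So every limit of the laws of the~$\tau_n$ is $\Gamma$-invariant, and it equals~$m$ by Lemma~\ref{lem:haar}.
\end{proof}

\section{Optimal parameter spaces and stable complexity}\label{sec:proofs}

We now combine the two constructions.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $\ifsv M^X=\sv M$, then Proposition~\ref{prop:lower} applies to a minimising sequence of parametrised fundamental cycles. By Lemma~\ref{lem:wc}, $X$ weakly contains~$Y$.

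Conversely, let $X$ weakly contain~$Y$. By Lemma~\ref{lem:wc}, after removing a null set we can apply Proposition~\ref{prop:upper} to the constant sequence~$X$. The resulting triangulations~$\mathcal D_x$ are ordered. So the sum of their straight simplices, with signs given by the orientation, is a locally finite fundamental cycle~$c_x$ of~$\Hyp^3$. The vertices lie in~$V$ and the edges have length at most~$2R$. Thus all simplices belong to finitely many $\Gamma$-orbits, with representatives $\sigma_1,\dots,\sigma_k$. Let $f_j(x)$ be the coefficient of~$\sigma_j$ in~$c_x$. Then $\sum_jf_j\otimes\sigma_j$ is an $X$-parametrised fundamental cycle of norm $\mass(\mathcal D)\leq\sv M+\eps'$, where $\eps'>0$ is arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tri}]
The group~$\Gamma$ is finitely generated and residually finite. So its profinite completion is the coset tree of a chain~$(\Gamma_n)_n$ of normal subgroups with trivial intersection. Since $Y$ is ergodic, $(\Gamma/\Gamma_n)_n$ models~$Y$ by Theorem~\ref{thm:emd} and Lemma~\ref{lem:wc}. We apply Proposition~\ref{prop:upper} with $\eps':=\eps\vol(M)/v_3$.

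For large~$n$, the triangulation associated with the trivial coset is $\Gamma_n$-invariant. It descends to a triangulation of $W:=\Gamma_n\backslash\Hyp^3$ with
\[ [\Gamma:\Gamma_n]\cdot\mass(\mathcal D)\leq(1+\eps)\cdot\vol(W)/v_3 \]
tetrahedra. If $M$ is closed, we take~$n$ so large that every non-trivial element of~$\Gamma_n$ moves every point of~$V$ by more than~$4R$. Then the quotient is simplicial.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:complexity}]
We use the following results of~\cite{FFM}. The invariant~$c_\infty$ is additive under connected sums and on the pieces of the JSJ decomposition, and it vanishes on Seifert manifolds. For closed $3$-manifolds, $\sv M\leq c_\infty(M)$. If $M$ is moreover irreducible with infinite fundamental group, then $c_\infty(M)=\sigma_\infty(M)$.

The $2$-skeleton of the cell decomposition dual to a triangulation as in Theorem~\ref{thm:tri} is a simple spine with one vertex for each tetrahedron. Its complement consists of a ball for each finite vertex and a collar for each cusp. Thus $c_\infty(N)\leq\vol(N)/v_3$ for every hyperbolic piece~$N$. By geometrisation and additivity, $c_\infty(M)$ is at most the sum of these numbers over all hyperbolic pieces of~$M$. This sum is~$\sv M$~\cite{Gromov,Soma}.
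\end{proof}

\section{Parameter spaces that are not optimal}\label{sec:price}

In this section, $M$ is closed. We exhibit actions that do not weakly contain~$Y$.

\subsection{Bernoulli shifts}

Let $a,b\in\Gamma$ generate a free group~$F$ of rank~$2$. For a finite partition~$\alpha$ of a probability space with a measure preserving $F$-action, we set
\begin{align*}
\Phi(\alpha)&:=H(a\alpha\mid\alpha)+H(b\alpha\mid\alpha)-H(\alpha)\\
&\phantom{:}=H(\alpha\vee a\alpha)+H(\alpha\vee b\alpha)-3H(\alpha),
\end{align*}
where $H$ is Shannon entropy. For an invariant $\sigma$-algebra~$\mathcal A$, we define $\Phi(\alpha\mid\mathcal A)$ by conditioning all terms on~$\mathcal A$.

\begin{lem}[fine partitions of~$Y$]\label{lem:part}
There are finite partitions~$\alpha_k$ of~$Y$ such that:
\begin{enumerate}
\item for every $\gamma\in\Gamma$, the entropies $H_m(\gamma\alpha_k\mid\alpha_k)$ are bounded in~$k$;
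\item $H_\nu(\alpha_k)\to\infty$ for every non-atomic probability measure~$\nu$ on~$Y$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose a maximal $1/k$-separated subset of the ball $B(T_0,k)\subset Y$ and partition this ball into the associated nearest-point cells. Add the complement of the ball as one more cell. There are at most $e^{O(k)}$ cells, and the last one has exponentially small measure.

The other cells have diameter at most~$2/k$. Since $\gamma^{-1}$ is Lipschitz, the $\gamma^{-1}$-image of each of them meets a number of cells that is bounded independently of~$k$. This packing bound is uniform on~$Y$, because it can be checked in~$G$. The last cell contributes at most its measure times~$O(k)$ to the conditional entropy. This proves~(1).

For a non-atomic~$\nu$, the maximal measure of a cell tends to~$0$. This proves~(2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:price}(1)]
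Let $\beta$ be the coordinate partition of the Bernoulli shift~$\{0,1\}^F$. Bowen~\cite{Bowen} proved that $\inf_r\Phi\bigl(\bigvee_{|g|\leq r}g\xi\bigr)$ is the same for all finite generating partitions~$\xi$ of this action, namely~$H(\beta)$. For every finite partition~$\alpha$, subadditivity of entropy therefore gives
\[ H(\beta)\leq\Phi(\alpha\vee\beta)\leq\Phi(\alpha)+4H(\beta\mid\alpha)-3H(\beta\mid\alpha)\leq\Phi(\alpha)+H(\beta). \]
So $\Phi\geq0$ on~$\{0,1\}^F$. This inequality passes to all weakly contained $F$-actions. The restriction of~$X$ to~$F$ is a Bernoulli shift, and it is weakly contained in~$\{0,1\}^F$~\cite{AW}. On the other hand, $\Phi(\alpha_k)\to-\infty$ on~$Y$ by Lemma~\ref{lem:part}. Hence, $X$ does not weakly contain~$Y$, and Theorem~\ref{thm:main} applies.
\end{proof}

\subsection{Random coverings of the fibre}

The Farber property of a chain and the inequalities in Theorem~\ref{thm:price}(2) are inherited from a finite covering of~$M$. By virtual fibring~\cite{Agol}, we may thus work in the following situation.

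\begin{setup}
Let $\Gamma=\Sigma\rtimes\langle\varphi\rangle$, where $\Sigma$ is the fundamental group of an oriented closed surface~$S$ of genus $g\geq2$, with standard generators $a_1,b_1,\dots,a_g,b_g$. We fix a hyperbolic metric on~$S$ and take $a:=a_1$, $b:=b_1$ in the definition of~$\Phi$.
\end{setup}

\begin{defi}[generic inclusion]
Let $\Lambda'\subset\Lambda$ be finite index subgroups of~$\Sigma$, let $Z':=\Sigma/\Lambda'$ and $Z:=\Sigma/\Lambda$, and let $i\geq1$. The inclusion is \emph{$i$-generic} if:
\begin{itemize}
\item[(G1)] $\Phi(\alpha\mid Z)\geq-1/i$ for every partition~$\alpha$ of~$Z'$ into at most $i$ sets, where we condition on the fibres of $Z'\to Z$;
\item[(G2)] the surface associated with~$\Lambda'$ has the same Laplace spectrum in~$[0,1/8]$, with multiplicities, as the one associated with~$\Lambda$;
\item[(G3)] every non-trivial element of~$\Sigma$ of word length at most~$i$ fixes at most $|Z'|/i$ points of~$Z'$.
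\end{itemize}
\end{defi}

\begin{lem}[random inclusions are generic]\label{lem:generic}
Fix $\Lambda$ and~$i$. A uniformly random subgroup of index~$N$ in~$\Lambda$ is $i$-generic with probability tending to~$1$ as $N\to\infty$.
\end{lem}

\begin{proof}
Consider a uniformly random homomorphism from~$\Lambda$ to the symmetric group of degree~$N$. Magee, Naud, and Puder~\cite[Theorem~1.5]{MNP} proved that, with probability tending to~$1$, the associated covering has no new eigenvalues below any given number smaller than~$3/16$. This gives~(G2), and it shows that the action is transitive with probability tending to~$1$. Conditioned on transitivity, the stabiliser of a point is a uniformly random subgroup of index~$N$. Magee and Puder~\cite{MP} proved that the expected number of fixed points of any given non-trivial element of~$\Lambda$ is bounded in~$N$. This gives~(G3).

For~(G1), lift the standard cell structure of~$S$ to the covering associated with~$\Lambda$. The random action on $Z'=Z\times\{1,\dots,N\}$ is obtained by labelling the $2g|Z|$ edges by permutations, uniformly subject to trivial holonomy around each $2$-cell.

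We use the Frobenius--Mednykh formula (see~\cite[Appendix]{LZ}). Let $P$ be a compact connected oriented surface, with a cell structure that has $e$ interior edges and $f$ two-cells. Given labels on the boundary edges, with boundary holonomies $c_1,\dots,c_r$, the number of admissible labellings of the interior edges is
\[ (N!)^{e-f}\sum_\rho(\dim\rho)^{\chi(P)}\prod_{j=1}^r\operatorname{tr}\rho(c_j), \]
where $\rho$ runs through the irreducible representations of the symmetric group. If $P$ is closed, the sum is at least~$1$. If $P$ has positive genus, each summand has absolute value at most~$1$, so the sum is at most the partition number $p(N)=e^{O(\sqrt N)}$.

Hence, there are at least $(N!)^{(2g-1)|Z|}$ admissible labellings in total. Now fix the labels on the lifts of $a$ and~$b$. The curve $[a,b]$ cuts off a subsurface of~$S$ of genus $g-1\geq1$ that carries the other generators. Applying the formula to the components of its preimage, we find at most $(N!)^{(2g-3)|Z|}p(N)^{|Z|}$ extensions. So the probability of any event concerning the labels on the lifts of $a$ and~$b$ is at most $e^{O(\sqrt N)}$ times its probability for independent uniform labels.

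It remains to show that (G1) fails with exponentially small probability for independent uniform labels. For a map $\alpha\colon Z'\to\{1,\dots,i\}$, a point $z\in Z$, and $s\in\{a,b\}$, let $\pi_z$ and $\pi_{z,s}$ be the distributions of $\alpha(z')$ and of $(\alpha(z'),\alpha(sz'))$ for $z'$ in the fibre over~$z$. There are polynomially many possibilities for these data, and they determine $\Phi(\alpha\mid Z)$.

By Stirling's formula, the number of maps~$\alpha$ with given $(\pi_z)_z$ is $\exp\bigl(N\sum_zH(\pi_z)+O(\log N)\bigr)$. For each of them, the label at~$(z,s)$ produces a given~$\pi_{z,s}$ with probability
\[ \exp\bigl(N(H(\pi_{z,s})-H(\pi_z)-H(\pi_{sz}))+O(\log N)\bigr). \]
The expected number of maps with given data is thus
\[ \exp\bigl(N|Z|\cdot\Phi(\alpha\mid Z)+O(\log N)\bigr). \]
Summing over all data with $\Phi(\alpha\mid Z)<-1/i$ completes the proof.
\end{proof}

\subsection{Towers of generic inclusions}

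To pass from one inclusion to a tower of unbounded length, we need that two jointly invariant random tessellations cannot be close without being equal with high probability. The proof is a drift argument in the style of Eskin and Margulis~\cite{EM}.

\begin{lem}[separation]\label{lem:sep}
There is a $\theta>0$ with the following property. If $\lambda$ is a $\Sigma$-invariant probability measure on $Y\times Y$ with marginals~$m$ and $\int\min(1,d)\,d\lambda\leq\theta$, then $\lambda$ gives measure greater than~$1/2$ to the diagonal.
\end{lem}

\begin{proof}
Choose five conjugates of~$a$ in~$\Sigma$ with distinct repelling fixed points, and let $\ell>0$ be their translation length. For each of them, the sum of the non-expanding eigenspaces in $\mathfrak{sl}_2(\mathbb C)$ consists of the vector fields that vanish at the repelling fixed point. A non-zero element of $\mathfrak{sl}_2(\mathbb C)$ has at most two zeros on the sphere. By compactness, every unit vector is uniformly far from at least three of these five subspaces. So the $k$-th powers $\gamma_1,\dots,\gamma_5$ of the five elements satisfy
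\[ \sum_{j=1}^5\log\frac{|\Ad(\gamma_j)v|}{|v|}\geq3k\ell-2k\ell-O(1)\geq2 \]
for all $v\neq0$, once $k$ is large enough. We fix such a~$k$.

Off the diagonal, let $\psi:=\log d$ and $\Psi:=\sum_{j=1}^5(\psi\circ\gamma_j-\psi)$. Since the $\gamma_j$ are bi-Lipschitz, $|\Psi|\leq L$ for some constant~$L$. The integral of~$\Psi$ over the complement of the diagonal is~$0$. This follows from invariance of~$\lambda$, by truncating~$\psi$ and applying dominated convergence.

Let $\zeta:=1/(5L+5)$, and choose a compact set $Q\subset Y$ with $m(Q)\geq1-\zeta$. We have $\gamma\exp(v)T=\exp(\Ad(\gamma)v)\gamma T$. Hence, there is a $\delta\in(0,1)$ such that $\Psi\geq1$ on
\[ U:=\{(T,T')\mid T\in Q,\ 0<d(T,T')<\delta\}. \]
Let $U'$ be the set of all other pairs off the diagonal. Then $\lambda(U)\leq L\cdot\lambda(U')$ and $\lambda(U')\leq\zeta+\theta/\delta$. For $\theta:=\delta\zeta$, we obtain $\lambda(U\cup U')\leq2/5$.
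\end{proof}

\begin{prop}[generic towers do not model~$Y$]\label{prop:tower}
Let $(N_i)_{i\geq1}$ be positive integers. For each~$n$, let
\[ \Sigma=\Lambda^n_0\supset\Lambda^n_1\supset\dots\supset\Lambda^n_n \]
be a tower whose $i$-th inclusion is $i$-generic and has index~$N_i$. Then the sequence of $\Sigma$-spaces $Z_n:=\Sigma/\Lambda^n_n$ does not model the $\Sigma$-space~$Y$.
\end{prop}

\begin{proof}
Assume that there are modelling maps $\tau_n\colon Z_n\to Y$. Let $u_n(i)$ be the average of $\min\bigl(1,d(\tau_n(z),\tau_n(z'))\bigr)$ over all pairs $z,z'\in Z_n$ with the same image in~$\Sigma/\Lambda^n_i$. Then $u_n(n)=0$. Let $j_n$ be minimal with $u_n(j_n)\leq\theta$.

Let $\Omega$ be the measure-theoretic ultraproduct of the~$Z_n$ along a non-principal ultrafilter~\cite{CKT}. All limits in this proof are taken along this ultrafilter. By tightness, $\tau:=\lim\tau_n$ is defined almost everywhere. It is an equivariant map $\Omega\to Y$ with law~$m$. By~(G2), the surfaces associated with the~$\Lambda^n_n$ have a uniform spectral gap. So the Schreier graphs of the~$Z_n$ are uniform expanders~\cite{Brooks}, and hence $\Omega$ is ergodic.

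For a sequence of levels $i_n\leq n$, the ultraproduct of the sets $\Sigma/\Lambda^n_{i_n}$ defines an invariant $\sigma$-algebra~$\mathcal A$ on~$\Omega$. Let $(\nu_\omega)_{\omega\in\Omega}$ be the conditional law of~$\tau$ given~$\mathcal A$. It is equivariant, so $\lambda:=\int\nu_\omega\otimes\nu_\omega\,d\omega$ is an invariant measure with marginals~$m$. Conditional expectations commute with ultralimits, and therefore
\begin{equation}\label{eq:u}
\int\min(1,d)\,d\lambda=\lim u_n(i_n).
\end{equation}
The function $\omega\mapsto\nu_\omega(\{\tau(\omega)\})$ is invariant. By ergodicity, it is almost everywhere equal to a constant~$w$, and $w$ is the $\lambda$-measure of the diagonal. If $w=0$, then almost all~$\nu_\omega$ are non-atomic. If $w>0$, then almost all~$\nu_\omega$ are uniform measures on $1/w$ points.

First take $i_n:=j_n$, and call the resulting $\sigma$-algebra~$\mathcal A'$. By \eqref{eq:u} and Lemma~\ref{lem:sep}, we have $w>1/2$, and so $w=1$. Thus $\tau$ is $\mathcal A'$-measurable. Since $m$ is non-atomic, $\mathcal A'$ is infinite, which forces $\lim j_n=\infty$.

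Now take $i_n:=j_n-1$, and let $\mathcal A$, $\nu_\omega$, $w$ refer to this choice. Every finite $\mathcal A'$-measurable partition~$\alpha$ is an ultraproduct of partitions of the sets $\Sigma/\Lambda^n_{j_n}$. As $\lim j_n=\infty$, condition~(G1) gives
\begin{equation}\label{eq:rel}
H(\alpha\mid\mathcal A)\leq H(a\alpha\mid\alpha\vee\mathcal A)+H(b\alpha\mid\alpha\vee\mathcal A).
\end{equation}
We apply this to~$\tau^{-1}(\alpha_k)$. By Lemma~\ref{lem:part}(1), the integrals $\int H_{\nu_\omega}(\alpha_k)\,d\omega$ are bounded in~$k$. By Lemma~\ref{lem:part}(2) and Fatou's lemma, $w>0$.

Fix a Borel linear order on~$Y$, and let $\alpha$ be the partition of~$\Omega$ according to the position of~$\tau(\omega)$ among the $1/w$ atoms of~$\nu_\omega$. It is $\mathcal A'$-measurable, and $H(\alpha\mid\mathcal A)=\log(1/w)$. Together, $\alpha$ and~$\mathcal A$ determine~$\tau$. By equivariance, they also determine $a\alpha$ and~$b\alpha$. So the right hand side of~\eqref{eq:rel} vanishes, and $w=1$. Now \eqref{eq:u} shows that $\lim u_n(j_n-1)=0$. This contradicts $u_n(j_n-1)>\theta$.
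\end{proof}

\subsection{Construction of the chain}

\begin{proof}[Proof of Theorem~\ref{thm:price}(2)]
We construct finite index subgroups $\Sigma_n\subset\Sigma$ and integers~$k_n$ such that $\varphi^{k_n}$ normalises~$\Sigma_n$. We start with $\Sigma_0:=\Sigma$ and $k_0:=1$.

Suppose that $\Sigma_{n-1}$ and $k_{n-1}$ are given. There are only finitely many subgroups $\varphi^j\Sigma_{n-1}\varphi^{-j}$. By Lemma~\ref{lem:generic}, we can choose~$N_n$ such that, in each of them, a random subgroup of index~$N_n$ is $n$-generic with probability at least $1-2^{-n-1}$. Let $k_n$ be a proper multiple of~$k_{n-1}$ such that $\varphi^{k_n}$ normalises all subgroups of index~$N_n$ in~$\Sigma_{n-1}$. Conjugation by~$\varphi^j$ takes uniformly random subgroups to uniformly random subgroups. Averaging over~$j$, we find a subgroup $\Sigma_n\subset\Sigma_{n-1}$ of index~$N_n$ such that
\[ \varphi^j\Sigma_n\varphi^{-j}\subset\varphi^j\Sigma_{n-1}\varphi^{-j} \]
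is $n$-generic for all but a proportion $2^{-n-1}$ of the residues $j\in\Z/k_n$.

The groups $\Gamma_n:=\Sigma_n\rtimes\langle\varphi^{k_n}\rangle$ form a chain. The $\Sigma$-orbits in~$\Gamma/\Gamma_n$ are the sets $\Sigma/\varphi^j\Sigma_n\varphi^{-j}$ with $j\in\Z/k_n$, and they all have the same size. An element outside~$\Sigma$ has no fixed points for large~$n$, because $k_n\to\infty$. By~(G3), a non-trivial element of~$\Sigma$ fixes a proportion of at most $1/n+2^{-n-1}$ of the points for large~$n$. Hence, the chain is Farber. Moreover, for at least half of the residues $j\in\Z/k_n$, the tower $(\varphi^j\Sigma_i\varphi^{-j})_{i\leq n}$ is $i$-generic at every level~$i$. We call the corresponding orbits \emph{generic}.

Assume that $(\Gamma/\Gamma_n)_n$ models~$Y$, with maps~$\tau_n$. Pick a $\Sigma$-orbit $Z\subset\Gamma/\Gamma_n$ uniformly at random, and let $\lambda_Z$ be the law of~$\tau_n|_Z$. For each $\gamma\in\Sigma$, the average of $\min\bigl(1,d(\tau_n(\gamma z),\gamma\tau_n(z))\bigr)$ over~$Z$ tends to~$0$ in probability. The expectation of~$\lambda_Z$ tends to~$m$. Consequently, the distributions of the random measures~$\lambda_Z$ are tight, and each of their limits is concentrated on $\Sigma$-invariant measures and has barycentre~$m$. Since $m$ is $\Sigma$-ergodic, it follows that $\lambda_Z\to m$ in probability.

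At least half of the orbits are generic. So we can choose generic orbits~$Z_n$ such that the restrictions $\tau_n|_{Z_n}$ model the $\Sigma$-space~$Y$. This contradicts Proposition~\ref{prop:tower}.

Thus $(\Gamma/\Gamma_n)_n$ does not model~$Y$. The sequences $\isv{M_n}/[\Gamma:\Gamma_n]$ and $\sigma(M_n)/[\Gamma:\Gamma_n]$ are non-increasing and bounded below by~$\sv M$. By Proposition~\ref{prop:lower}, neither of them converges to~$\sv M$.
\end{proof}

\end{document}
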